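\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Hy}{\mathsf H}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\KO}{KO}
\DeclareMathOperator{\KSp}{KSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sq}{Sq}

\begin{document}

\title{Algebraic structures on symplectic bundles over projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
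We prove that, on a quasi-projective scheme of dimension $n$ over an infinite field, every symplectic Grothendieck--Witt class of rank $2m\ge n$ is the class of a symplectic bundle. For even $n$ this bound is optimal. As a consequence, every topological symplectic bundle of rank $2m\ge n$ on $\PP^n$ is algebraic. On projective spaces of even dimension, this solves the algebraisation problem for symplectic bundles in the whole stable range.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{symplectic bundle} on a complex variety $X$ is a vector bundle $V$ of rank $2m$ with a non-degenerate alternating form $\wedge^2V\to\OO_X$. Equivalently, it is a principal bundle under $\Sp(2m,\C)$. Forgetting the algebraic structure gives a topological symplectic bundle on $X(\C)$, which amounts to a quaternionic vector bundle of rank $m$. We call a topological symplectic bundle \emph{algebraic} if it arises in this way.

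Deciding which topological bundles on $\PP^n$ are algebraic is a classical problem, for which we refer to \cite{Har,OSS}. Schwarzenberger \cite{Sch} solved it on the plane. Atiyah and Rees \cite{AR} proved that all bundles of rank $2$ on $\PP^3$ are algebraic. They treated the bundles with $c_1=0$ as symplectic bundles, classified them by symplectic K-theory, and realised them by a construction of Horrocks \cite{Hor}. B\u{a}nic\u{a} and Putinar \cite{BP} later dealt with all smooth projective threefolds.

In higher dimension, two weaker forms of the problem are understood. Zibrowius \cite{Zib} showed that on a smooth cellular variety every topological symplectic bundle is \emph{stably} algebraic. More precisely, its class comes from the Grothendieck--Witt group $\GW^-(X)$ of formal differences of algebraic symplectic bundles. Asok, Bachmann and Hopkins \cite{ABH} recently announced that every topological vector bundle on $\PP^n$ becomes algebraic after pull-back to the Jouanolou device, an affine variety fibred in affine spaces over $\PP^n$. Neither statement provides a bundle of prescribed rank on $\PP^n$ itself.

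Here we work in the stable range $n\le 2m+1$, where $n=\dim X$. In this range a topological symplectic bundle of rank $2m$ is determined by its stable class. The question is thus whether a formal difference of rank $2m$ can be represented by a single symplectic bundle. For affine $X$ this follows from Serre's splitting theorem, which allows one to split off trivial hyperbolic planes, see \cite{Ser,Bas}. For projective $X$ the same argument only removes planes $\OO_X(-l)\oplus\OO_X(l)$ with $l\gg0$, and each removal alters the class.

Our main result, Theorem \ref{main}, answers the question affirmatively whenever $2m\ge n$. It holds for any quasi-projective scheme over an infinite field, possibly singular, and for forms with values in any line bundle.

The proof has a geometric and an arithmetic ingredient. The first is a self-dual monad which exchanges $\OO_X(-l)\oplus\OO_X(l)$ for $\OO_X(-b)\oplus\OO_X(b)$ in the class of a given bundle. It is modelled on the generalised null correlation bundles of \cite{Ein}, except that one of its entries is zero. This allows $b$ to be larger than $l$, so that the class can be moved in both directions. Each exchange makes the bundle more complicated, and the degrees in a sequence of exchanges have to grow geometrically. The second ingredient is therefore a solution of the Prouhet--Tarry--Escott problem with geometrically growing entries. It yields a sequence of exchanges whose total effect is zero, and changing a single entry then produces the correction that we want.

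We obtain the following applications, always for $2m\ge n$.
\begin{enumerate}
\item Every topological symplectic bundle of rank $2m$ on $\PP^n$ is algebraic, see Theorem \ref{Pn}.
\item The same holds on smooth cellular projective varieties of dimension $n$, such as rational homogeneous spaces and smooth projective toric varieties, see Corollary \ref{cellular}.
\item The Chern classes of algebraic symplectic bundles of rank $2m$ on $\PP^n$ are restricted only by the vanishing of the odd classes and by Schwarzenberger's congruences, see Corollary \ref{chern}.
\item Each topological type on $\PP^n$ carries infinitely many algebraic structures, see Proposition \ref{unbounded}.
\end{enumerate}

For even $n$ the inequality $2m\ge n$ describes the whole stable range, and Theorem \ref{main} fails for every smaller rank. For odd $n$ one rank of the stable range is not covered, namely $2m=n-1$. On $\PP^3$ this is the case treated in \cite{AR}. We do not settle it for $n\ge5$, see Remark \ref{odd}.

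\medskip

Section \ref{general} fixes the notation and collects the facts on Grothendieck--Witt groups that we need. In Section \ref{construction} we prove the main theorem and discuss the bound on the rank. Section \ref{topology} makes the comparison with topological bundles, and Section \ref{projective} deals with projective spaces. The Appendix works out an example of rank $4$ on $\PP^4$.

\section{General set-up and Grothendieck--Witt classes}\label{general}

In this section and the next one, $k$ is an infinite field of any characteristic, and $X$ is a connected quasi-projective $k$-scheme of dimension $n$. We fix a very ample line bundle $\OO_X(1)$ and an arbitrary line bundle $L$. A subbundle is a subsheaf with locally free quotient.

\subsection{General set-up}

We shall use the following standard general position statement, which goes back to \cite{Ser}.

\begin{lem}\label{position}
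A globally generated vector bundle $F$ of rank $r$ on $X$ has a section whose zero locus has dimension at most $n-r$. In particular, $F$ has a nowhere vanishing section if $r>n$.
\end{lem}

\begin{proof}
Let $W$ be a finite-dimensional space of sections generating $F$. The pairs $(p,s)\in X\times W$ with $s(p)=0$ form a vector bundle of rank $\dim W-r$ over $X$. The fibres of its projection to $W$ therefore have dimension at most $n-r$ over a dense open subset of $W$, and they are empty there if $r>n$. This open subset has a $k$-point because $k$ is infinite.
\end{proof}

Let $\K_0(X)$ be the Grothendieck ring of vector bundles on $X$, and put $u=[\OO_X(-1)]$.

\begin{lem}\label{sums}
We have $(1-u)^{n+1}=0$. Moreover, if the integers $b_1,\dots,b_J$ and $l_1,\dots,l_J$ satisfy $\sum_jb_j^i=\sum_jl_j^i$ for $i=1,\dots,n$, then:
\[
\sum_j u^{b_j}=\sum_j u^{l_j}\quad\text{in }\K_0(X).
\]
\end{lem}

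\begin{proof}
By Lemma \ref{position}, $\OO_X(1)^{n+1}$ has a nowhere vanishing section. Its Koszul complex is exact, which gives the first relation. Hence, for all $a\in\Z$:
\[
u^a=\sum_{i=0}^n\binom ai(u-1)^i.
\]
Since $\binom ai$ is a polynomial of degree $i$ in $a$, the integers $\sum_j\binom{b_j}i$ and $\sum_j\binom{l_j}i$ agree for $i\le n$.
\end{proof}

\subsection{Symplectic bundles and their classes}

A symplectic bundle with values in $L$ is a vector bundle $V$ with a form $\omega:\wedge^2V\to L$ that induces an isomorphism $V\simeq V^*\otimes L$. We write $V^-$ for the same bundle with the form $-\omega$. A subbundle $N\subset V$ is \emph{isotropic} if $N\subset N^\perp$, and \emph{Lagrangian} if $N=N^\perp$. If $N$ is isotropic, then $N^\perp/N$ is again a symplectic bundle. Every line subbundle is isotropic, because $\omega$ is alternating.

A vector bundle $F$ gives rise to the \emph{hyperbolic} bundle $\Hy(F)=F\oplus(F^*\otimes L)$, with the form:
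\[
\omega\big((f,\varphi),(f',\varphi')\big)=\varphi'(f)-\varphi(f').
\]
The Grothendieck--Witt group $\GW^-(X,L)$ is generated by the isometry classes of symplectic bundles, subject to two kinds of relations: $[V\perp V']=[V]+[V']$, and $[V]=[\Hy(N)]$ whenever $N\subset V$ is Lagrangian. The rank defines a homomorphism $\GW^-(X,L)\to2\Z$. We omit $L$ from the notation when $L=\OO_X$.

The next lemma is well known. We include its proof, which works in every characteristic.

\begin{lem}\label{GW}
The following hold in $\GW^-(X,L)$.
\begin{enumerate}[i)]
\item The rule $F\mapsto[\Hy(F)]$ defines a homomorphism $\Hy:\K_0(X)\to\GW^-(X,L)$.
\item $[V]+[V^-]=[\Hy(V)]$ for every symplectic bundle $V$.
\item $[V]=[N^\perp/N]+[\Hy(N)]$ for every isotropic subbundle $N\subset V$.
\end{enumerate}
\end{lem}

\begin{proof}
Given an exact sequence $0\to F'\to F\to F''\to0$, the subbundle $F'\oplus(F''^*\otimes L)$ is Lagrangian in $\Hy(F)$. As $\Hy(F''^*\otimes L)\simeq\Hy(F'')$, we get i). The diagonal is Lagrangian in $V\perp V^-$, which proves ii).

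For iii), put $Q=N^\perp/N$. The inclusion into $V$ and the projection onto $Q$ embed $N^\perp$ as a Lagrangian subbundle of $V\perp Q^-$. By i) and ii):
\[
[V]+[Q^-]=[\Hy(N^\perp)]=[\Hy(N)]+[\Hy(Q)]=[\Hy(N)]+[Q]+[Q^-].\qedhere
\]
\end{proof}

\section{Main construction}\label{construction}

We ask for which $m$ every class of rank $2m$ in $\GW^-(X,L)$ is the class of a symplectic bundle. We first record the restriction that comes from Chern classes.

\subsection{A necessary condition}

\begin{lem}\label{necessary}
If $n\ge2m+2$, then $\GW^-(\PP^n)$ contains a class of rank $2m$ which is not the class of a symplectic bundle.
\end{lem}

\begin{proof}
Take $\xi=\Hy\big(m+(1-u)^{2m+2}\big)$, and let $h$ be the hyperplane class. The class underlying $\xi$ in $\K_0(\PP^n)$ is $2m+(1-u)^{2m+2}+(1-u^{-1})^{2m+2}$. Its Chern character is $2m+2h^{2m+2}$, up to terms of higher degree. Newton's identities then give:
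\[
c_{2m+2}(\xi)=-2\,(2m+1)!\,h^{2m+2}\neq0,
\]
which is impossible for a bundle of rank $2m$.
\end{proof}

\subsection{The condition is sufficient in even dimension}

For even $n$, Lemma \ref{necessary} shows that we must assume $2m\ge n$. Our main result says that this assumption is enough, for either parity of $n$.

\begin{thm}\label{main}
Let $X$ be a connected quasi-projective scheme of dimension $n$ over an infinite field, and let $L$ be a line bundle on $X$. Every class $\xi\in\GW^-(X,L)$ of rank $2m\ge n$ is the class of a symplectic bundle of rank $2m$ on $X$.
\end{thm}

We first find a bundle of the right rank, whose class differs from $\xi$ by a sum of terms $\Hy(u^a-u^c)$. We then construct the exchange described in the Introduction. Finally, we combine several exchanges so as to remove the unwanted terms one at a time. We assume $2m\ge n$ throughout.

\subsubsection{Proof of the main theorem I. Getting the rank}

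\begin{claim}\label{rank}
There are a symplectic bundle $V$ of rank $2m$ and integers $a_1,\dots,a_N,c$ such that:
\[
\xi=[V]+\sum_{i=1}^N\Hy(u^{a_i}-u^c).
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{rank}]
Write $\xi=[V_1]-[V_2]$ for symplectic bundles $V_1$ and $V_2$. Choose a surjection $\OO_X(-c)^N\to V_2$, and call $F$ its kernel. By Lemma \ref{GW}:
\[
-[V_2]=[V_2^-]-[\Hy(V_2)]=[V_2^-]+[\Hy(F)]-N\,\Hy(u^c).
\]
Thus $\xi=[U_0]-N\,\Hy(u^c)$, where $U_0=V_1\perp V_2^-\perp\Hy(F)$ has rank $2m+2N$.

Suppose that $1\le i\le N$ and that $U_{i-1}$ has been defined, of rank $2m+2(N-i+1)$. This rank exceeds $n$. By Lemma \ref{position}, for $a_i\gg0$ there is a line subbundle $N_i\simeq\OO_X(-a_i)$ of $U_{i-1}$. Put $U_i=N_i^\perp/N_i$, so that $[U_{i-1}]=[U_i]+\Hy(u^{a_i})$. The bundle $V=U_N$ is as required.
\end{proof}

\subsubsection{Proof of the main theorem II. Exchanging hyperbolic planes}

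Fix an integer $e\ge0$ such that $L(e)$ and $L^{-1}(e)$ are globally generated.

\begin{prop}\label{exchange}
Let $V$ be a symplectic bundle of rank $2m\ge n$. Let $l$ and $b$ be integers such that $V(l)$ is globally generated, $l\ge3e$ and $l+b\ge e$. Then there is a symplectic bundle $V'$ of rank $2m$ such that:
\begin{enumerate}[i)]
\item $[V']=[V]+\Hy(u^b-u^l)$;
\item $V'(t)$ is globally generated for all $t\ge4\max(l,|b|)$.
\end{enumerate}
\end{prop}

\begin{proof}
The bundle $V(l)\oplus L(l+b)$ is globally generated and has rank $2m+1>n$. By Lemma \ref{position} it has a nowhere vanishing section $(\sigma,x)$. Consider the symplectic bundle:
\[
U=V\perp\Hy(\OO_X(-b))=V\oplus\OO_X(-b)\oplus L(b),
\]
and the section $s=(\sigma,0,x)$ of $U(l)$. It vanishes nowhere, so it defines a line subbundle $N\simeq\OO_X(-l)$ of $U$. We set $V'=N^\perp/N$. In other words, $V'$ is the cohomology of the monad:
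\begin{equation}\label{monad}
\OO_X(-l)\xrightarrow{\ s\ }V\oplus\OO_X(-b)\oplus L(b)\xrightarrow{\ \omega(s,\cdot)\ }L(l).
\end{equation}
Lemma \ref{GW} gives $[V']+\Hy(u^l)=[U]=[V]+\Hy(u^b)$, which is i).

For ii), put $\mu=\max(l,|b|)$. All three summands of $U(\mu+e)$ are globally generated. The second map of \eqref{monad} is surjective with kernel $N^\perp$, so its Koszul complex is exact. This yields surjections:
\[
\wedge^2U\otimes L^{-1}(-l)\twoheadrightarrow N^\perp\twoheadrightarrow V'.
\]
Hence $V'(t)$ is globally generated for $t\ge2(\mu+e)+l+e$. This bound is at most $4\mu$, because $3e\le l\le\mu$.
\end{proof}

We call $V'$ an \emph{exchange of type $(l,b)$} of $V$. Note that $b>l$ is allowed: the middle entry of $s$, which would be a section of $\OO_X(l-b)$, is not used. Note also that the bound in ii) does not depend on $V$.

\subsubsection{Proof of the main theorem III. Correcting the class}

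By Claim \ref{rank}, it remains to prove the following.

\begin{claim}\label{correct}
Let $V$ be a symplectic bundle of rank $2m$, and let $a,c\in\Z$. Then $[V]+\Hy(u^a-u^c)$ is the class of a symplectic bundle of rank $2m$.
\end{claim}

We need an arithmetic lemma. Its proof is the classical counting argument for the Prouhet--Tarry--Escott problem \cite[Chapter XXI]{HW}, with the variables confined to widely separated intervals.

\begin{lem}\label{PTE}
There are $J\ge1$ and non-negative integers $l_1,\dots,l_J,b_1,\dots,b_J$ such that:
\begin{enumerate}[i)]
\item $b_1=0<l_1$;
\item $l_{j+1}\ge5\max(l_j,b_j)$ for $1\le j<J$;
\item $\sum_jb_j^i=\sum_jl_j^i$ for $1\le i\le n$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $R=1+n(n+1)/2$, and let $M$ be a positive integer. Consider the tuples $(y_1,\dots,y_R)\in\Z^R$ such that:
\[
10^jM\le y_j<2\cdot10^jM\qquad\text{for }j=1,\dots,R.
\]
There are at least $M^R$ of them. The sum $\sum_jy_j^i$ is a positive integer not exceeding $R(2\cdot10^RM)^i$. So the vector formed by the first $n$ power sums takes at most $CM^{R-1}$ values, where $C$ depends only on $n$. For $M>C$ we thus find two distinct tuples $(y_j)$ and $(z_j)$ with the same first $n$ power sums.

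Let $p$ be the first index with $y_p\neq z_p$. After swapping the tuples if necessary, we have $z_p<y_p$. Set $J=R-p+1$, and for $j=1,\dots,J$ define:
\[
l_j=y_{p+j-1}-z_p,\qquad b_j=z_{p+j-1}-z_p.
\]
These integers are non-negative and satisfy i). Deleting common entries and translating preserve the equality of the power sums of exponents $0,\dots,n$, so iii) holds. Finally, for $p\le j<R$ we have $y_{j+1}\ge5\max(y_j,z_j)$. Hence $y_{j+1}-z_p\ge5\big(\max(y_j,z_j)-z_p\big)$, which is ii).
\end{proof}

\begin{proof}[Proof of Claim \ref{correct}]
Take $l_j$ and $b_j$ as in Lemma \ref{PTE}. In particular $l_j\ge1$ for all $j$. For a positive integer $D$, put:
\[
\lambda_j=Dl_j+c\quad(1\le j\le J),\qquad \beta_1=a,\qquad \beta_j=Db_j+c\quad(2\le j\le J).
\]
We choose $D\ge5(|a|+|c|)$ so large that $V(\lambda_1)$ is globally generated, and that $\lambda_j\ge3e$ and $\lambda_j+\beta_j\ge e$ for all $j$. Writing $\mu_j=\max(l_j,b_j)\ge1$, we have for $j<J$:
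\begin{equation}\label{growth}
\lambda_{j+1}\ge5D\mu_j-|c|\ge4\big(D\mu_j+|a|+|c|\big)\ge4\max(\lambda_j,|\beta_j|).
\end{equation}

Starting from $V_0=V$, let $V_j$ be an exchange of type $(\lambda_j,\beta_j)$ of $V_{j-1}$. This is possible at every step, because $V_j(\lambda_{j+1})$ is globally generated by \eqref{growth} and Proposition \ref{exchange} ii). We end with a symplectic bundle $V_J$ of rank $2m$ and class:
\[
[V_J]=[V]+\Hy\Big(\sum_j(u^{\beta_j}-u^{\lambda_j})\Big).
\]
Since $b_1=0$, we can write:
\[
\sum_j(u^{\beta_j}-u^{\lambda_j})=u^a-u^c+\sum_j\big(u^{Db_j+c}-u^{Dl_j+c}\big).
\]
The tuples $(Db_j+c)$ and $(Dl_j+c)$ have the same first $n$ power sums, so the last sum is zero by Lemma \ref{sums}. This proves Claim \ref{correct}. Applying it $N$ times to the bundle of Claim \ref{rank} proves Theorem \ref{main}.
\end{proof}

\begin{rem}\label{odd}
The only case left undecided by Lemma \ref{necessary} and Theorem \ref{main} is $n=2m+1$. Claim \ref{rank} still holds there, but the section $(\sigma,x)$ in Proposition \ref{exchange} may vanish at finitely many points. Deleting these points at each exchange, we find that every class of rank $2m$ is represented by a symplectic bundle on the complement of a finite subset of $X$. Our argument does not extend this bundle to $X$.
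\end{rem}

\section{Topological symplectic bundles}\label{topology}

From now on $k=\C$, $L=\OO_X$, and $X$ is a connected projective variety of dimension $n$. Let $\KSp^0(X)$ be the Grothendieck group of topological symplectic bundles on $X(\C)$. A topological symplectic bundle with a Lagrangian subbundle $N$ is isomorphic to $\Hy(N)$. Forgetting the algebraic structure therefore defines a homomorphism:
\[
\tau:\GW^-(X)\to\KSp^0(X).
\]

\begin{thm}\label{criterion}
A topological symplectic bundle $E$ of rank $2m\ge n$ on $X(\C)$ is algebraic if and only if its class lies in the image of $\tau$.
\end{thm}

\begin{proof}
The condition is clearly necessary. Conversely, suppose that $[E]=\tau(\xi)$. Then $\xi$ has rank $2m$, and Theorem \ref{main} gives an algebraic symplectic bundle $V$ of rank $2m$ with $\tau([V])=[E]$.

Let $\Sp(m)$ be the compact symplectic group, which is a maximal compact subgroup of $\Sp(2m,\C)$. Since $\Sp(j+1)/\Sp(j)=S^{4j+3}$, the fibre of $B\Sp(m)\to B\Sp$ is $(4m+2)$-connected. So the map $[Y,B\Sp(m)]\to[Y,B\Sp]$ is bijective for every CW complex $Y$ of dimension at most $4m+2$. As $X(\C)$ is a finite CW complex of dimension $2n\le4m$, the topological symplectic bundles $V$ and $E$ are isomorphic.
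\end{proof}

Recall that a variety is \emph{cellular} if it has a filtration by closed subvarieties whose successive differences are disjoint unions of affine spaces. Zibrowius \cite{Zib} proved that, for a smooth cellular complex variety, the comparison maps $\GW^q(X)\to\KO^{2q}(X(\C))$ are isomorphisms for all $q$. For $q=2$ this is the map $\tau$. We deduce:

\begin{cor}\label{cellular}
On a smooth cellular complex projective variety of dimension $n$, every topological symplectic bundle of rank $2m\ge n$ is algebraic.
\end{cor}

\section{Symplectic bundles on projective spaces}\label{projective}

On $\PP^n$ the surjectivity of $\tau$ can be checked directly, so the results of this section do not depend on \cite{Zib}. Recall that the algebraic and the topological Grothendieck rings of $\PP^n$ both equal $\Z[u]/(1-u)^{n+1}$.

\subsection{Existence of algebraic structures}

\begin{thm}\label{Pn}
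Every topological symplectic bundle of rank $2m\ge n$ on $\PP^n$ is algebraic.
\end{thm}

\begin{proof}
By Theorem \ref{criterion}, it is enough to show that the topological hyperbolic map $\K^0(\PP^n)\to\KSp^0(\PP^n)$ is surjective. This map is part of Bott's exact sequence:
\[
\K^0(\PP^n)\xrightarrow{\ \Hy\ }\KSp^0(\PP^n)\xrightarrow{\ \eta\ }\KSp^{-1}(\PP^n).
\]
The last group is $\KO^{-5}(\PP^n)$, and it vanishes by \cite{Fuj}. Indeed, the only terms of the Atiyah--Hirzebruch spectral sequence that contribute to it are the groups $\HH^{2j}(\PP^n,\Z/2)$ with $j\equiv2\pmod4$. The differential $d_2$ into such a group is reduction modulo $2$ followed by $\Sq^2$. It is surjective, because $\Sq^2(h^{j-1})=h^j$ for even $j$.
\end{proof}

The total Chern classes of topological complex vector bundles on $\PP^n$, of arbitrary rank, are characterised by Schwarzenberger's congruences, see \cite[Chapter I, \S6]{OSS}.

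\begin{cor}\label{chern}
Let $2m\ge n$. A class $c=1+c_1h+\dots+c_nh^n$ is the total Chern class of an algebraic symplectic bundle of rank $2m$ on $\PP^n$ if and only if it is the total Chern class of a topological complex vector bundle and $c_i=0$ for all odd $i$.
\end{cor}

\begin{proof}
The conditions are necessary because a symplectic bundle is isomorphic to its dual. If they hold, there is a class $\zeta\in\K_0(\PP^n)$ of rank $0$ with total Chern class $c$. Its Chern character has no terms of odd degree. Hence $\zeta=\zeta^*$, where the duality $*$ sends $u$ to $u^{-1}$.

Put $z=u+u^{-1}-2=u^{-1}(u-1)^2$. Duality acts by $(-1)^i$ on the $i$-th graded piece of the $(u-1)$-adic filtration. So the leading term of a non-zero self-dual class has even degree $2j$, and it can be removed by subtracting an integral multiple of $z^j$. It follows that $\zeta$ is an integral combination of the powers $z^j$ with $j\ge1$.

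Each such power is a symmetric Laurent polynomial in $u$, whose constant term $(-1)^j\binom{2j}j$ is even. Therefore $\zeta=\theta+\theta^*$ for some $\theta\in\K_0(\PP^n)$ of rank $0$. We conclude by applying Theorem \ref{main} to $\Hy(m+\theta)$.
\end{proof}

\subsection{Unbounded families}

B\u{a}nic\u{a} \cite{Ban} studied non-trivial algebraic structures on topologically trivial bundles of rank $2$, according to their degree of instability. In our range of ranks, every topological type has arbitrarily unstable structures.

\begin{prop}\label{unbounded}
Let $E$ be a topological symplectic bundle of rank $2m\ge n\ge1$ on $\PP^n$. For every sufficiently large $l$, there is an algebraic structure $V_l$ on $E$ with $\HH^0(V_l(-l))\neq0$. In particular, $E$ has infinitely many non-isomorphic algebraic structures.
\end{prop}

\begin{proof}
Let $V$ be an algebraic structure on $E$, given by Theorem \ref{Pn}. Take $l\ge1$ such that $V(l)$ is globally generated, and let $V_l$ be an exchange of type $(l,l)$ of $V$. Then $[V_l]=[V]$. As in the proof of Theorem \ref{criterion}, $V_l$ is topologically isomorphic to $E$.

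The middle entry of $s=(\sigma,0,x)$ is zero, so the last summand $\OO_{\PP^n}(l)$ in the middle term of \eqref{monad} is orthogonal to $s$. It thus maps to $V_l$. This map is non-zero provided that $\sigma\neq0$, which holds because $x$ has zeros and $s$ has none.

Finally, any fixed bundle has no sections after a sufficiently negative twist, so the bundles $V_l$ fall into infinitely many isomorphism classes.
\end{proof}

\appendix
\section*{Appendix: construction of an explicit example}

The integers provided by Lemma \ref{PTE} are very large, but particular classes can be reached with a few exchanges of small degree. We use the identity $3^2+4^2=5^2$ to build a symplectic bundle of rank $4$ on $\PP^4$ with $c_2=0$ and $c_4<0$. Here $L=\OO_{\PP^4}$ and $e=0$.

\begin{step}
Apply an exchange of type $(3,0)$ to the trivial symplectic bundle of rank $4$.
\end{step}

Let $x_0,\dots,x_4$ be homogeneous coordinates, and take $\sigma=(x_0^3,x_1^3,x_2^3,x_3^3)$ and $x=x_4^3$. We obtain the cohomology bundle $V_1$ of a monad:
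\[
\OO_{\PP^4}(-3)\to\OO_{\PP^4}^6\to\OO_{\PP^4}(3).
\]
The Koszul complex exhibits $V_1$ as a quotient of $\OO_{\PP^4}(-3)^{15}$. In particular $V_1(4)$ is globally generated.

\begin{step}
Apply an exchange of type $(4,5)$ to $V_1$.
\end{step}

A general section of $V_1(4)$, together with a general form of degree $9$, gives a monad:
\[
\OO_{\PP^4}(-4)\to V_1\oplus\OO_{\PP^4}(-5)\oplus\OO_{\PP^4}(5)\to\OO_{\PP^4}(4).
\]
Its cohomology $V_2$ is a symplectic bundle of rank $4$, with total Chern class:
\[
c(V_2)=\frac{1-25h^2}{(1-9h^2)(1-16h^2)}=1-144h^4.
\]

\end{document}
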